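\documentclass[reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\tH}{\tilde{H}}
\newcommand{\tC}{\tilde{C}}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\title{On the homotopy type of arrangements of subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

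\begin{abstract}
The intersection lattice of a complex subspace arrangement, labelled by codimension, determines the integral cohomology ring, the rational homotopy type and the stable homotopy type of the complement. We prove that it does not determine the homotopy groups, however highly connected the complement is, and that every finite discrepancy occurs. We also show that in no positive characteristic is there a combinatorial model for the cochain algebra of simply connected complements. Finally we determine how the homotopy type behaves under conjugation: an automorphism of $\C$ preserves the homotopy types of all simply connected complements if and only if it fixes the maximal real cyclotomic field.
\end{abstract}

\maketitle

\section*{Introduction}

Since the work of Orlik and Solomon \cite{OS80}, the central question on arrangements has been how much of the topology of the complement can be read from the poset of intersections. Let $\A$ be an arrangement of linear subspaces of arbitrary codimension in $\C^d$, with complement $M_\A$. We say that two arrangements in $\C^d$ have the \emph{same combinatorics} if some bijection between them preserves the codimension of every intersection. The combinatorics determines:
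\begin{itemize}
\item the cohomology groups of $M_\A$, by Goresky and MacPherson \cite{GM88};
\item its stable homotopy type, by Ziegler and \v{Z}ivaljevi\'c \cite{ZZ93};
\item its rational homotopy type, by De Concini and Procesi \cite{DCP95}, with a small model due to Yuzvinsky \cite{Yu02};
\item its integral cohomology ring, by Deligne, Goresky and MacPherson \cite{DGM00} and by de Longueville and Schultz \cite{dLS01}.
\end{itemize}
Moci and Pagaria \cite{MP} carried this programme to arrangements of subtori, whose local models are subspace arrangements. They computed the cohomology groups and gave a rational model. Related results are in \cite{DCG20,Za22,BPP24}.

The invariant missing from this list is the homotopy type itself. For hyperplanes, Rybnikov \cite{Ry11} showed that the fundamental group is not combinatorial. Neither is the torsion of its lower central series quotients \cite{AGV20}, nor its profinite completion \cite{Su26}, and it can change under Galois conjugation \cite{ACGM17}. These results say nothing about arrangements of codimension at least $2$, whose complements are simply connected. For instance, embedding Rybnikov's arrangements in a larger space suspends their complements, and the difference between them disappears. To our knowledge, it was not known whether the homotopy type of a simply connected complement is combinatorial.

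In this paper we show that it is not. The ranks of the homotopy groups are combinatorial by \cite{DCP95}, but their torsion can differ in any prescribed way.

\begin{thmx}\label{thm:A}
Let $r\geq 1$ and let $G_1,\dots,G_s$ be finite abelian groups. There exist arrangements $\A_1,\dots,\A_s$ with the same combinatorics and $r$-connected complements, an integer $k$ and a finitely generated abelian group $K$ such that
\[ \pi_k(M_{\A_j})\cong K\oplus G_j \qquad\text{for } j=1,\dots,s. \]
The arrangements can be defined over a cyclotomic field, and over $\Q$ if all the $G_j$ are killed by $2$.
\end{thmx}

The failure occurs at every prime in a fixed dimension, and it is visible on cochains. Thus no algebra built from the combinatorics can play the role of Yuzvinsky's model in positive characteristic.

\begin{thmx}\label{thm:B}
Let $p$ be a prime. Among the pairs of arrangements in $\C^{16}$ with the same combinatorics and $4$-connected complements, there is
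\begin{enumerate}
\item a pair for which the $p$-primary torsion subgroups of $\pi_{27}$ have different orders;
\item a pair for which the cochain algebras with coefficients in $\F_p$ are not quasi-isomorphic as differential graded algebras.
\end{enumerate}
\end{thmx}

Our examples are distinguished by roots of unity. The last result shows that, for conjugate arrangements, roots of unity are all that the homotopy type can see. For an automorphism $\sigma$ of the field $\C$, let $\A^\sigma$ be obtained by applying $\sigma$ to the equations of $\A$.

\begin{thmx}\label{thm:C}
For an automorphism $\sigma$ of $\C$ the following are equivalent:
\begin{enumerate}
\item $M_{\A^\sigma}\simeq M_\A$ for every arrangement $\A$ of subspaces of codimension at least $2$;
\item $\sigma$ fixes $\cos(2\pi/N)$ for every $N\geq 1$.
\end{enumerate}
If (2) fails, then for every $r$ there is an arrangement with $r$-connected complement for which $M_{\A^\sigma}\not\simeq M_\A$.
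\end{thmx}

Our proof starts from a flat line bundle on a $2$-dimensional complex $P$, with Chern class $c\in H^2(P)$. We attach to it a hyperplane arrangement and three further subspaces. The combinatorics does not depend on the bundle, but the first homology of the hyperplane complement relative to the three subspaces is $H^2(P)/\langle c\rangle$ (Lemma \ref{lem:tot}). We then raise the codimensions by adding variables. The new complement has a polyhedral model (Proposition \ref{prop:model}), from which the relative homology group emerges as a direct summand of a homotopy group (Theorem \ref{thm:summand}). For Theorem \ref{thm:C} we recover $c$ itself, up to sign, from the attaching map of the top cell. The converse implication combines \'etale homotopy theory with the arithmetic theory of Sullivan and Wilkerson.

Several ingredients are adapted from earlier work. The hyperplanes are a two-dimensional version of Zaslavsky's arrangements of gain graphs \cite{Zas91}. Roots of unity attached to cycles were used to distinguish line arrangements in \cite{AFG17}. Relative homology groups of pairs of arrangements were studied by Dupont \cite{Du17}. Our model is a variant of the polyhedral product \cite{BBCG10}.

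\tableofcontents

\section{Cocycles and arrangements of subspaces}

We write $[3]=\{1,2,3\}$. Homology and cohomology have integer coefficients unless others are indicated. If all the subspaces of an arrangement have codimension at least $c$, its complement is $(2c-2)$-connected by general position.

\begin{definition}
A finite simplicial complex $P$ is \emph{admissible} if it is pure of dimension $2$, its vertices are coloured by $[3]$ so that each triangle has one vertex of each colour, and every connected union of at most six triangles is null-homotopic in $P$.
\end{definition}

A sufficiently fine iterated barycentric subdivision of a pure $2$-complex is admissible. Applying this to a Moore space, we get for every $N\geq 2$ an admissible $P$ with $H^2(P)=\Z/N$. We always list the vertices of a simplex by increasing colour.

Let $g$ be a $1$-cocycle on $P$ with values in $\C^*$, so that $g_{uv}g_{vw}=g_{uw}$ for every triangle $uvw$. Write $g_{uv}=\exp(2\pi i\gamma_{uv})$. The coboundary $\delta\gamma$ has integer values, and its class
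\[ c(g)\in H^2(P) \]
does not depend on the choice of $\gamma$. We have $c(g^a)=a\,c(g)$. By the Bockstein sequence, if $H^2(P)=\Z/N$ there is a cocycle $g$ with values in the $N$-th roots of unity such that $c(g)$ is a generator.

Let $W=W_1\oplus W_2\oplus W_3$ with $W_i=\C^2$. For each vertex $v$ of colour $i$ choose a linear form $\beta_v$ on $W_i$, and extend it by zero to the other summands. We attach a linear form on $W$ to each simplex of $P$:
\[ x_u=\beta_u,\qquad x_{uv}=\beta_u+g_{uv}\beta_v,\qquad x_{uvw}=\beta_u+g_{uv}\beta_v+g_{uw}\beta_w. \]
For $S\subseteq[3]$ let $W^S=\{w\in W\mid w_i=0 \text{ for } i\in S\}$. By the cocycle condition, if $\tau$ is a triangle and $S\neq[3]$, then the restriction of $x_\tau$ to $W^S$ is a nonzero multiple of $x_\rho$, where $\rho$ is the face of $\tau$ with colours $[3]\setminus S$.

Consider the matrix with six columns whose rows are the $x_\tau$, for $\tau$ a triangle. Its minors are polynomials in $\beta=(\beta_v)$. We always take $\beta$ with rational coefficients and \emph{generic}: no minor vanishes at $\beta$ unless it is the zero polynomial. One choice of $\beta$ serves for any finite set of cocycles.

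\begin{lemma}\label{lem:generic}
\leavevmode
\begin{enumerate}
\item Distinct simplices with the same colours have non-proportional forms, and any three of the forms $x_\tau$ are linearly independent.
\item For every set $T$ of triangles and every $S\subseteq[3]$, the rank of the family $(x_\tau|_{W^S})_{\tau\in T}$ does not depend on $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
By genericity the forms $\beta_v$ of a given colour are nonzero and pairwise independent. This gives the first claim. Among three distinct triangles there is one, say $\tau$, with a vertex $v$ that belongs to neither of the others. As $\beta_v$ varies, $x_\tau$ runs over an affine plane not containing $0$, which spans a space of dimension $3$. So for generic $\beta$ it is not in the span of the other two forms.

A minor involves at most six triangles. On their union $g$ is a coboundary, say $g_{uv}=h_u^{-1}h_v$, and there
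\[ x_{uvw}=h_u^{-1}(h_u\beta_u+h_v\beta_v+h_w\beta_w). \]
Up to a nonzero factor, the minor is therefore the corresponding minor for the trivial cocycle, evaluated at $(h_v\beta_v)$. Hence whether it is the zero polynomial does not depend on $g$. This proves (2).
\end{proof}

Fix positive integers $m_1,m_2,m_3,b$ and set
\begin{equation}\label{eq:numbers}
n_i=2m_i+2,\qquad n=n_1+n_2+n_3,\qquad k=2b+n+1.
\end{equation}
We assume throughout that $2b>n$, so that $k\leq 4b$.

\begin{definition}
In the space $V=W\oplus\C^{m_1}\oplus\C^{m_2}\oplus\C^{m_3}\oplus\C^b$, with points $(w,y_1,y_2,y_3,z)$, consider the subspaces
\[ A_\tau=\{x_\tau(w)=0,\ z=0\},\qquad B_i=\{w_i=0,\ y_i=0\}. \]
For $I\subseteq[3]$, the arrangement $\A_I(g)$ consists of all the $A_\tau$ and of the $B_i$ with $i\in I$. We denote its complement by $M_I(g)$. We omit the index when $I=[3]$.
\end{definition}

\begin{proposition}\label{prop:comb}
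The combinatorics of $\A_I(g)$ does not depend on $g$.
\end{proposition}

\begin{proof}
The intersection of the $B_i$ with $i\in S$ has codimension $\sum_{i\in S}(m_i+2)$. Intersecting further with the $A_\tau$, for $\tau$ in a nonempty set $T$, adds $b$ plus the rank considered in Lemma \ref{lem:generic}(2).
\end{proof}

We now describe the invariant that does depend on $g$. Let $Y=(Y^S)_{S\subseteq[3]}$ be a family of spaces with $Y^S\subseteq Y^{S'}$ for $S'\subseteq S$. For $J\subseteq[3]$ let $\Tot_J Y$ be the total complex of the cube of augmented chain complexes $\tC_*(Y^S)$, for $S\subseteq J$, where $\tC_q(Y^S)$ has total degree $q+|S|$. We write $\Tot Y$ when $J=[3]$.

Let $U=W\setminus\bigcup_\tau\ker x_\tau$ and $U^S=U\cap W^S$. Then $U^{[3]}$ is empty. For $S\neq[3]$, the space $U^S$ is the complement in $W^S$ of the distinct hyperplanes $\ker x_\rho$, where $\rho$ has colours $[3]\setminus S$. The winding numbers of the $x_\tau$ identify $H_1(U)$ with the group of cochains $C^2(P)$.

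Let $T'\subset\Tot U$ be the subcomplex of the terms with $S\neq[3]$. The quotient is $\Z$ in degree $2$, since $\tC_*(\emptyset)$ is $\Z$ in degree $-1$.

\begin{lemma}\label{lem:tot}
The complex $T'$ has no homology in degrees $\leq 0$, and $H_1(T')=H^2(P)$. The connecting homomorphism $\Z\to H_1(T')$ sends $1$ to $\pm c(g)$. Hence $\Tot U$ has no homology in degrees $\leq 0$, and
\[ H_1(\Tot U)=H^2(P)/\langle c(g)\rangle. \]
\end{lemma}

\begin{proof}
For $S\neq[3]$ the space $U^S$ is connected. So $T'$ has no homology in degrees $\leq0$, and $H_1(T')$ is the cokernel of $\bigoplus_i H_1(U^{\{i\}})\to H_1(U)$. The source is generated by the meridians of the hyperplanes $\ker x_e$, for $e$ an edge. Along such a meridian, $x_\tau$ has winding number $1$ if $e\subset\tau$ and $0$ otherwise. Its image in $C^2(P)$ is thus $\pm\delta e$, and the cokernel is $H^2(P)$.

Choose points $a_i\in U\cap W_i$ and, for $i<j$, paths $\ell_{ij}$ from $a_i$ to $a_j$ in $U\cap(W_i\oplus W_j)$. By the definition of the total complex, the connecting homomorphism sends $1$ to the class of the loop $\ell=\ell_{12}\ell_{23}\ell_{13}^{-1}$, up to sign.

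For each vertex $v$ of colour $i$ choose a logarithm $\lambda_v$ of $\beta_v(a_i)$. If the edge $uv$ has colours $i<j$, then along $\ell_{ij}$ the form $x_{uv}$ goes from $\beta_u(a_i)$ to $g_{uv}\beta_v(a_j)$. Its logarithm therefore increases by $\lambda_v-\lambda_u+2\pi\sqrt{-1}\,\gamma_{uv}$, for some $\gamma_{uv}$ with $\exp(2\pi\sqrt{-1}\,\gamma_{uv})=g_{uv}$. The same increase holds for $x_\tau$, for every triangle $\tau\supset uv$. Summing over the three paths, the winding number of $x_{uvw}$ along $\ell$ is $\gamma_{uv}+\gamma_{vw}-\gamma_{uw}$. So $\ell$ represents $c(g)$.
\end{proof}

\section{A polyhedral model for the complement}

Let $\Sp_i$ be the unit sphere of $W_i\oplus\C^{m_i}$. It has odd dimension $n_i+1$. We give it a base point of the form $*=(0,y_i^0)$. Set $X=\Sp_1\times\Sp_2\times\Sp_3$, and let $X_S=\prod_{i\in S}\Sp_i$, embedded in $X$ by means of the base points.

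\begin{definition}
A \emph{cube} is a family $D=(D^S)_{S\subseteq[3]}$ of pointed CW-complexes such that $D^S$ is a subcomplex of $D^{S'}$ for $S'\subseteq S$. For $I\subseteq[3]$ we put
\[ Z_I(D)=\bigcup_{S\subseteq I}D^S\times X_S\ \subseteq\ D^\emptyset\times X_I, \]
and $Z(D)=Z_{[3]}(D)$.
\end{definition}

The cellular chains of $\Sp_i$ have zero differential, so
\begin{equation}\label{eq:HZ}
H_*(Z_I(D))=\bigoplus_{S\subseteq I}H_{*-\sum_{i\in S}(n_i+1)}(D^S).
\end{equation}

Our main example is the cube $D_g$ given by the semialgebraic sets
\[ D_g^S=\{(w,z)\in W^S\times\C^b\mid z\neq0 \text{ or } w\in U\}, \]
with a base point $(0,z^0)$. The space $D_g^\emptyset$ is $2b$-connected, and $D_g^{[3]}\simeq S^{2b-1}$. We have an equality of pairs
\[ (W^S\times\C^b,D_g^S)=(W^S,U^S)\times(\C^b,\C^b\setminus 0). \]
By the K\"unneth theorem, the cube of complexes $\tC_*(D_g^S)$ is quasi-isomorphic to the cube $\tC_*(U^S)$ with degrees raised by $2b$.

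\begin{proposition}\label{prop:model}
There is a homotopy equivalence $Z_I(D_g)\simeq M_I(g)$.
\end{proposition}

\begin{proof}
The set $D_g^\emptyset$ is open in $W\times\C^b$. Let $\epsilon(w,z)$ be half the distance from $(w,z)$ to its complement, and define
\[ \Psi\big((w,z),(w_i',y_i)_{i\in[3]}\big)=\big(w+\epsilon(w,z)\,w',\ y_1,y_2,y_3,\ z\big). \]
Since $|w'|<2$, the image avoids the $A_\tau$. It also avoids $B_i$. Indeed, either $(w_i',y_i)=*$, and then $y_i\neq0$, or $w_i=0$, and then $(\epsilon w_i',y_i)\neq0$. So $\Psi$ maps $Z_I(D_g)$ to $M_I(g)$. Both spaces are simply connected, and it suffices to prove that $\Psi$ is a homology equivalence.

For $i\in I$ let $R_i\subset M_I(g)$ be defined by $w_i=0$ and $y_i\in\R_{<0}\,y_i^0$. It is a closed submanifold of real codimension $n_i+1$. Its preimage under $\Psi$ is the set where the coordinate in $\Sp_i$ is the antipode of $*$. Filter $M_I(g)$ by the open sets of points that lie on at most $j$ of the $R_i$, and filter $Z_I(D_g)$ by their preimages.

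Let $E_S$ be the set of points that lie on $R_i$ exactly for $i\in S$. Its normal bundle is trivial. The set $\C^{m_i}\setminus\R_{\leq0}\,y_i^0$ is star-shaped with respect to $y_i^0$. So moving $y_i$ linearly to $y_i^0$ for $i\notin S$, and to $-y_i^0$ for $i\in S$, retracts $E_S$ onto a copy of $D_g^S$. The set $\Psi^{-1}(E_S)$ also retracts onto $D_g^S$, by contracting the coordinates in $\Sp_i$ for $i\notin S$. It has a neighbourhood which is its product with a disc in $X_S$, and $\Psi$ sends these discs to normal discs of $E_S$.

By the Thom isomorphism, $\Psi$ induces isomorphisms on the relative homology of consecutive terms of the two filtrations. The five lemma concludes the proof.
\end{proof}

Let $F_I(D)$ be the homotopy fibre of the projection $Z_I(D)\to X_I$. Its points are the pairs $(d,\omega)$ where $\omega$ is a path in $X_I$ starting at the base point and $(d,\omega(1))\in Z_I(D)$. The base point of $D$ gives a section of the projection, so
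\begin{equation}\label{eq:split}
\pi_*(Z_I(D))=\pi_*(X_I)\oplus\pi_*(F_I(D)),\qquad \Omega Z_I(D)\simeq\Omega X_I\times\Omega F_I(D).
\end{equation}

Replacing the $i$-th coordinate by the base point, or the $i$-th path by the constant one, defines three commuting idempotent self-maps $e_1,e_2,e_3$ of $X$, of $Z(D)$ and of $F(D)=F_{[3]}(D)$. The product of the $e_i$ with $i\notin I$ is a retraction onto $X_I$, $Z_I(D)$ and $F_I(D)$ respectively.

If $\Gamma$ is a homotopy or homology group of one of these spaces, we get a decomposition $\Gamma=\bigoplus_{J\subseteq[3]}\Gamma^J$. Here $e_i$ acts on $\Gamma^J$ as zero for $i\in J$ and as the identity for $i\notin J$. In particular
\begin{equation}\label{eq:parts}
\pi_k(Z_I(D))=\bigoplus_{J\subseteq I}\pi_k(Z(D))^J.
\end{equation}
We call $\Gamma^{\tp}=\Gamma^{[3]}$ the \emph{top part}. Note that $\pi_*(X)^{\tp}=0$.

\begin{lemma}\label{lem:fibre}
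There is a chain of quasi-isomorphisms, natural in $D$,
\[ \tC_*(F(D))\simeq\bigoplus_{J\subseteq[3]}\Tot_J D\otimes\bigotimes_{i\in J}\tC_*(\Omega\Sp_i). \]
The summand indexed by $J$ computes $\tH_*(F(D))^J$.
\end{lemma}

\begin{proof}
Let $P_i$ be the space of paths in $\Sp_i$ starting at $*$, and let $\Omega_i\subset P_i$ be the loop space. Then
\[ F(D)=\bigcup_S D^S\times\prod_{i\in S}P_i\times\prod_{i\notin S}\Omega_i. \]
Hence $F(D)$ is obtained from $D$ by performing, once for each $i$, the operation that replaces a map $Y'\to Y$ by the homotopy pushout of
\[ Y\times\Omega_i\longleftarrow Y'\times\Omega_i\longrightarrow Y'\times P_i. \]
The chains of $\Omega_i$ and of $P_i$ split as $\Z\oplus\tC_*(\Omega_i)$ and $\Z\oplus\tC_*(P_i)$, and $\tC_*(P_i)$ is acyclic. So the chain complex of the homotopy pushout is naturally quasi-isomorphic to
\[ C_*(Y)\ \oplus\ \mathrm{Cone}\big(C_*(Y')\to C_*(Y)\big)\otimes\tC_*(\Omega_i), \]
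and $e_i$ is the projection onto the first summand. Applying this three times gives the statement.
\end{proof}

Recall that $\tH_*(\Omega\Sp_i)$ is $\Z$ in the positive degrees divisible by $n_i$, and zero in the other degrees.

\begin{proposition}\label{prop:top}
Let $D$ be a cube such that $D^\emptyset$ is $2b$-connected, every $D^S$ is $(2b-2)$-connected, and $\Tot D$ has no homology in degrees $\leq2b$. Then every $F_I(D)$ is $2b$-connected, $\tH_j(F(D))^{\tp}=0$ for $j<k$, and the Hurewicz map gives a natural isomorphism
\[ \pi_k(Z(D))^{\tp}\cong H_k(F(D))^{\tp}= H_{2b+1}(\Tot D). \]
\end{proposition}

\begin{proof}
The space $F_I(D)$ is simply connected by \eqref{eq:split}. Since $n_i\geq4$, Lemma \ref{lem:fibre} shows that it has no reduced homology in degrees $\leq2b$. So it is $2b$-connected. The same lemma shows that the top part of the homology of $F(D)$ starts in degree $2b+1+n=k$, where it equals $H_{2b+1}(\Tot D)$.

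By \eqref{eq:split} we have $\pi_k(Z(D))^{\tp}=\pi_k(F(D))^{\tp}$. Since $k\leq4b$, the Freudenthal theorem identifies $\pi_k(F(D))$ with the stable homotopy group. The idempotent $(1-e_1)(1-e_2)(1-e_3)$ splits off a wedge summand of the suspension spectrum of $F(D)$. The homotopy and the homology of this summand are the top parts. We conclude by applying the Hurewicz theorem to it.
\end{proof}

\section{Homotopy groups of arrangements of subspaces}

Write $Q(g)=H^2(P)/\langle c(g)\rangle$.

\begin{theorem}\label{thm:summand}
With $k$ as in \eqref{eq:numbers}, the group $Q(g)$ is a direct summand of $\pi_k(M(g))$, and
\[ \bigoplus_{|I|\text{ odd}}\pi_k(M_I(g))\ \cong\ Q(g)\oplus\bigoplus_{|I|\text{ even}}\pi_k(M_I(g)). \]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:tot}, the cube $D_g$ satisfies the hypotheses of Proposition \ref{prop:top}, and $H_{2b+1}(\Tot D_g)=Q(g)$. So the top part of $\pi_k(Z(D_g))$ is $Q(g)$. Now use Proposition \ref{prop:model} and \eqref{eq:parts}. A proper subset $J\subset[3]$ is contained in equally many sets $I$ of even and of odd cardinality, while $J=[3]$ appears only on the left.
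\end{proof}

The \emph{product} of two arrangements in $V'$ and $V''$ is the arrangement in $V'\times V''$ formed by the preimages of their subspaces. Its complement is the product of the complements, and its combinatorics is determined by that of the factors.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose $m_1,m_2,m_3,b$ so large that all the $M_I(g)$ are $r$-connected. This fixes $k$. Given $N\geq2$, take an admissible $P$ with $H^2(P)=\Z/N$. Let $g$ be the trivial cocycle, and let $g'$ be a cocycle with values in the $N$-th roots of unity such that $c(g')$ is a generator. Then $Q(g)=\Z/N$ and $Q(g')=0$. Set
\[ \mathcal B_N=\prod_{|I|\text{ odd}}\A_I(g)\times\prod_{|I|\text{ even}}\A_I(g'),\qquad
\mathcal B_N'=\prod_{|I|\text{ odd}}\A_I(g')\times\prod_{|I|\text{ even}}\A_I(g). \]
These arrangements have the same combinatorics by Proposition \ref{prop:comb}. By Theorem \ref{thm:summand},
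\[ \pi_k(M_{\mathcal B_N})\cong K_N\oplus\Z/N,\qquad \pi_k(M_{\mathcal B_N'})\cong K_N, \]
where $K_N$ is the sum of the groups $\pi_k(M_I(g))\oplus\pi_k(M_I(g'))$ with $|I|$ even.

Decompose each $G_j$ into cyclic groups. We let $\A_j$ be a product with one factor for each cyclic summand of each of the groups $G_1,\dots,G_s$. For a summand $\Z/N$ of $G_l$, this factor is $\mathcal B_N$ if $l=j$ and $\mathcal B_N'$ otherwise. Then $\pi_k(M_{\A_j})\cong K\oplus G_j$, where $K$ is the sum of the corresponding groups $K_N$. Since $\beta$ is rational, the coefficients of the equations lie in the field generated by the roots of unity that were used.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $m_1=m_2=m_3=1$ and $b=7$. Then $\dim V=16$, $n=12$ and $k=27$. All the subspaces have codimension at least $3$, so the complements are $4$-connected. Take $P$, $g$, $g'$ as in the previous proof, with $N=p$.

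Suppose that, for every $I$, the $p$-primary torsion subgroups of $\pi_{27}(M_I(g))$ and $\pi_{27}(M_I(g'))$ had the same order. Then $Q(g)$ and $Q(g')$ would have the same order by Theorem \ref{thm:summand}. This is false, and (1) follows.

By Proposition \ref{prop:top}, the top part of $H_{27}(F(D_g);\F_p)$ has dimension $1$, while that of $H_{27}(F(D_{g'});\F_p)$ is zero. By the same inclusion--exclusion, there is an $I$ such that $F_I(D_g)$ and $F_I(D_{g'})$ have different mod $p$ Betti numbers in some degree $\leq27$. These spaces are $14$-connected, so $\tH_j(\Omega F_I)\cong\tH_{j+1}(F_I)$ for $j\leq 26$, with any coefficients. By \eqref{eq:split}, the loop spaces of $M_I(g)$ and $M_I(g')$ have different Poincar\'e series over $\F_p$.

For a simply connected space $M$ of finite type, the Eilenberg--Moore theorem gives
\[ H^*(\Omega M;\F_p)=\mathrm{Tor}_{C^*(M;\F_p)}(\F_p,\F_p). \]
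The right-hand side depends only on the quasi-isomorphism type of the cochain algebra. This proves (2).
\end{proof}

\begin{remark}
An arrangement defined over $\Q$ is the tangent arrangement, at the identity, of an arrangement of subtori. Moci and Pagaria \cite[Section 3]{MP} describe the local cohomology of the complement of an arrangement of subtori in terms of the intervals of its poset of layers. Theorem \ref{thm:A} shows that these intervals, with their codimensions, do not determine the local homotopy groups.
\end{remark}

\section{Conjugate arrangements}

The groups $Q(g)$ do not distinguish a cocycle from its Galois conjugates. To prove Theorem \ref{thm:C} we first recover the class $c(g)$ itself. Until the end of Proposition \ref{prop:negative} we assume that
\[ m_1<m_2<m_3,\qquad 2b\geq n+4. \]
Then \eqref{eq:HZ} gives $H_{2b+1}(M(g))=H_1(U)=C^2(P)$.

Let $D_g'$ be the cube obtained from $D_g$ by replacing $D_g^{[3]}$ with its base point, and write $Z_g'=Z(D_g')$. The complex $\Tot D_g'$ is quasi-isomorphic to $T'$ with degrees raised by $2b$. By Lemma \ref{lem:tot} and Proposition \ref{prop:top},
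\begin{equation}\label{eq:skeleton}
\pi_k(Z_g')^{\tp}=H^2(P).
\end{equation}

\begin{lemma}\label{lem:cell}
The space $Z_g'$ has the homotopy type of a complex of dimension less than $k$, and $M(g)\simeq Z_g'\cup_\varphi e^{k+1}$. The attaching map $\varphi$ lies in the top part of $\pi_k(Z_g')$, and it equals $\pm c(g)$ under \eqref{eq:skeleton}.
\end{lemma}

\begin{proof}
For $S\neq[3]$, the hyperplane complement $U^S$ has free homology, concentrated in degrees $\leq 6-2|S|$. By \eqref{eq:HZ} the homology of $Z_g'$ is free and lies in degrees $\leq 2b+4+n_2+n_3\leq k-1$. The homology of the pair $(Z(D_g),Z_g')$ is $\Z$ in degree $2b-1+n+3=k+1$. Since these spaces are simply connected, the first assertion follows.

For $|I|=2$ the retraction $Z_g'\to Z_I(D_g')=Z_I(D_g)$ extends over $Z(D_g)$, so it kills $\varphi$. Hence $\varphi$ lies in the top part.

Finally, $\varphi$ is the boundary of a generator of
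\[ \pi_{k+1}(Z(D_g),Z_g')=\pi_{k+1}(F(D_g),F(D_g'))=H_{k+1}(F(D_g),F(D_g')). \]
By the naturality in Lemma \ref{lem:fibre}, its Hurewicz image is given by the connecting homomorphism of Lemma \ref{lem:tot}.
\end{proof}

Let $\eta_i\in\pi_{n_i+1}(Z_g')$ be the class of $\Sp_i$. For $\xi\in\pi_{2b+1}(D_g^\emptyset)=C^2(P)$, consider the Whitehead product
\[ \omega(\xi)=[[[\xi,\eta_1],\eta_2],\eta_3]\in\pi_k(Z_g'). \]
It is killed by each $e_i$, so it lies in the top part.

\begin{lemma}\label{lem:whitehead}
Under \eqref{eq:skeleton}, the element $\omega(\xi)$ is the cohomology class of $\pm\xi$.
\end{lemma}

\begin{proof}
By naturality it suffices to treat the cube $D$ in which $D^\emptyset=S^{2b+1}$ and the other spaces are points, with $\xi$ the fundamental class. Here $Z(D)=S^{2b+1}\vee X$, and the top part of $\pi_k$ is $\Z$ by Proposition \ref{prop:top}. We must show that $\omega(\xi)$ is not a proper multiple of another element.

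The ring $H_*(\Omega Z(D))$ is the free product of $H_*(\Omega S^{2b+1})=\Z[\iota]$ and $H_*(\Omega X)=\Z[u_1,u_2,u_3]$. The adjoint of $\omega(\xi)$ has Hurewicz image $\pm[[[\iota,u_1],u_2],u_3]$. In this commutator the monomial $\iota u_1u_2u_3$ has coefficient $\pm1$.
\end{proof}

\begin{proposition}\label{prop:class}
Let $f\colon M(g)\to M(g')$ be a homotopy equivalence, and let $\xi\in C^2(P)=H_{2b+1}(M(g))$ represent $c(g)$. Then $f_*\xi$ represents $\pm c(g')$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:cell} and cellular approximation, $f$ restricts to a homotopy equivalence $Z_g'\to Z_{g'}'$ that sends the attaching map $\varphi$ to $\pm\varphi'$. By Lemmas \ref{lem:cell} and \ref{lem:whitehead} we have $\varphi=\pm\omega(\xi)$.

The fibre $F(D'_{g'})$ is $2b$-connected. Hence $\pi_{n_i+1}(Z'_{g'})$ is the sum of $\Z\eta_i$ and of the finite groups $\pi_{n_i+1}(\Sp_j)$ with $j<i$. So $f$ sends $\eta_i$ to $\pm\eta_i$ plus classes carried by the spheres $\Sp_j$ with $j<i$. Similarly, it sends the homotopy class $\xi$ to $f_*\xi\in\pi_{2b+1}(D_{g'}^\emptyset)$ plus a class carried by $X$.

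Expand the image of $\omega(\xi)$ by multilinearity. One term is $\pm\omega(f_*\xi)$. Every other term is carried by $X$, or it misses one of the three spheres and is carried by $Z_I(D'_{g'})$ for some $I\neq[3]$. These terms have no component in the top part. Therefore $\varphi'=\pm\omega(f_*\xi)$, and we conclude by the two lemmas.
\end{proof}

It remains to control the action of $f$ on $C^2(P)$. We do this by adding subspaces of very large codimension.

\begin{proposition}\label{prop:negative}
Let $\zeta$ be a primitive $N$-th root of unity and suppose that $\sigma(\zeta)=\zeta^a$, with $a\not\equiv\pm1 \pmod N$. For every $r$ there is an arrangement $\A$ over $\Q(\zeta)$ with $r$-connected complement such that $M_{\A^\sigma}\not\simeq M_\A$.
\end{proposition}

\begin{proof}
Take $P$ with $H^2(P)=\Z/N$, and $g$ with values in the powers of $\zeta$ such that $c(g)$ is a generator. Take $m_1$ so large that $M(g)$ is $r$-connected. We have $\A(g)^\sigma=\A(g^a)$.

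Let $\varepsilon_\tau\in H^1(U)$ be the winding number of $x_\tau$. Number the pairs of distinct triangles by $j=4,\dots,s$. For the $j$-th pair $\{\tau,\tau'\}$ let $\Pi_j\subset W$ be the hyperplane $x_\tau=\lambda x_{\tau'}$, with $\lambda\in\Q$ generic. By Lemma \ref{lem:generic}(1), all the forms attached to triangles are nonzero on $\Pi_j$, and only $x_\tau$ and $x_{\tau'}$ become proportional there. Hence
\begin{equation}\label{eq:kernel}
\ker\big(H^1(U)\to H^1(U\cap\Pi_j)\big)=\Z(\varepsilon_\tau-\varepsilon_{\tau'}).
\end{equation}

Start from $M^{(3)}=M(g)$. For $j=4,\dots,s$ add new variables $y_j\in\C^{m_j}$, and let $M^{(j)}$ be obtained from $M^{(j-1)}\times\C^{m_j}$ by removing the subspace
\[ B_j=\{w\in\Pi_j,\ y_j=0\}. \]
We choose $m_j$ so that $\nu_j=2m_j+1$ is larger than $\dim_\R M^{(j-1)}+1$. Let $\A$ be the final arrangement, so that $M_\A=M^{(s)}$. It is $r$-connected.

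The projection $M^{(j)}\to M^{(j-1)}$ has a section, and by the Gysin sequence it induces isomorphisms in cohomology in degrees $<\nu_j$. The same sequence shows that $H^{\nu_j}(M_\A)=H^{\nu_j}(M^{(j)})$ is infinite cyclic. A generator $\theta_j$ is pulled back from the complement of $B_j$.

We claim that the annihilator of $\theta_j$ in $H^{2b+1}(M_\A)=H^1(U)$ is the group \eqref{eq:kernel}. Setting the variables $y_i$ with $i\neq j$ equal to nonzero constants retracts $M_\A$ onto
\[ M^*=(D_g^\emptyset\times\C^{m_j})\setminus B_j. \]
The classes in question are pulled back from $M^*$, so we may compute there. The Gysin sequence of $M^*$ is split by the section on which $y_j$ is constant, and $\theta_j$ vanishes on this section. So for $\varepsilon\in H^{2b+1}(D_g^\emptyset)$, the product $\varepsilon\theta_j$ is zero if and only if its residue along $B_j$ is zero. This residue is the restriction of $\varepsilon$ to $D_g^\emptyset\cap\{w\in\Pi_j\}$, which corresponds to the restriction from $U$ to $U\cap\Pi_j$. The claim follows. It holds in the same way for $\A^\sigma$.

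Suppose that there is a homotopy equivalence $M_\A\to M_{\A^\sigma}$. Composing it with the section and the projection gives a map $f\colon M(g)\to M(g^a)$. This map is a homology equivalence, hence a homotopy equivalence. The given equivalence preserves each $\theta_j$ up to sign. So $f^*$ multiplies each difference $\varepsilon_\tau-\varepsilon_{\tau'}$ by a sign. The relations
\[ (\varepsilon_\tau-\varepsilon_{\tau'})+(\varepsilon_{\tau'}-\varepsilon_{\tau''})=\varepsilon_\tau-\varepsilon_{\tau''} \]
force all these signs to have a common value $\kappa$.

Therefore, for every $\xi\in C^2(P)$, the cochain $f_*\xi-\kappa\xi$ takes the same value on all triangles. Such a cochain is a coboundary, because each triangle has exactly one edge with colours $1,2$. So $f_*\xi$ is cohomologous to $\kappa\xi$. Proposition \ref{prop:class} now gives $c(g)=\pm c(g^a)=\pm a\,c(g)$, a contradiction.
\end{proof}

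We turn to the converse. The varieties $M_\A$ and $M_{\A^\sigma}$ are isomorphic as abstract schemes. By the comparison theorem of Artin and Mazur \cite{AM69} (see also \cite{Sul74}), there is a homotopy equivalence of profinite completions
\[ \gamma\colon\widehat{M}_\A\longrightarrow\widehat{M}_{\A^\sigma} \]
that induces the canonical isomorphism in \'etale cohomology. The next lemma rests on the fact, going back to \cite{DGM00}, that the Goresky--MacPherson decomposition is canonical. We include the argument.

\begin{lemma}\label{lem:rational}
Suppose that $\sigma$ fixes all roots of unity. Then there is an isomorphism $H^*(M_{\A^\sigma};\Q)\to H^*(M_\A;\Q)$ whose extension to $\Q_\ell$ is $\gamma^*$ for every prime $\ell$.
\end{lemma}

\begin{proof}
Let $V$ be the ambient space. For $\mathcal S\subseteq\A$, the cohomology of $V$ with supports in $L=\bigcap\mathcal S$ has rank one and is generated by the Thom class, of degree $2\cd L$. These groups form the first page of the Mayer--Vietoris spectral sequence converging to $H^*(M_\A)$.

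The first differential has coefficients $0,\pm1$ determined by the combinatorics, and it preserves $L$. The second page is $\bigoplus_L E_L$. Here $E_L$ is, up to reindexing, the reduced homology of the open interval below the flat $L$. By the Goresky--MacPherson formula the sequence degenerates at this page.

For a flat $L\neq V$, let $M_L$ be the complement of the subspaces of $\A$ that contain $L$. Let $\phi_L$ be a linear form that vanishes on $L$ and on no flat properly containing $L$. The affine hyperplane $\phi_L=1$ misses $L$ and meets the larger flats transversally. So on second pages the restriction
\[ H^*(M_L)\longrightarrow H^*(M_L\cap\{\phi_L=1\}) \]
is the projection that kills $E_L$. In each degree, $E_L$ occupies a single step of the filtration. Hence the kernel of this restriction is canonically isomorphic to $E_L$. Pulling these kernels back to $M_\A$, and adding $E_V=H^0(M_\A)$, we get a map $\bigoplus_L E_L\to H^*(M_\A)$. It is an isomorphism, since it is one on associated graded spaces.

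This construction uses only algebraic maps and cohomology with supports. It can therefore be carried out with coefficients in $\Q$ or in $\ell$-adic \'etale cohomology, compatibly with the comparison isomorphism and with $\sigma$. Thom classes are canonical in cohomology with coefficients $\Q_\ell(\cd L)$, and $\sigma$ preserves the trivialization of $\Q_\ell(1)$ given by the roots of unity. So $\gamma^*$ is the identity of $\bigoplus_L E_L\otimes\Q_\ell$.
\end{proof}

Let $\Ad=\widehat{\Z}\otimes\Q$ be the ring of finite adeles. We recall the following description of the spaces with given rationalization and given completion.

\begin{theorem}[Sullivan \cite{Sul74,Sul77}, Wilkerson \cite{Wi76}]\label{thm:genus}
Let $Y$ be a simply connected finite CW-complex. There are a linear algebraic group $G$ over $\Q$ and a compact open subgroup $\mathcal K\subset G(\Ad)$ with the following properties.
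\begin{enumerate}
\item $G(\Q)$ is the group of homotopy classes of self-equivalences of $Y_\Q$, and $G$ acts algebraically on $H^*(Y;\Q)$ with unipotent kernel.
\item Let $Y'$ be another such complex. Equivalences $\alpha\colon Y_\Q\to Y'_\Q$ and $\gamma\colon\widehat Y\to\widehat{Y}'$ determine an element $\alpha^{-1}\gamma\in G(\Ad)$, which acts on $H^*(Y;\Ad)$ by $\gamma^*(\alpha^*)^{-1}$. The spaces $Y$ and $Y'$ are homotopy equivalent if and only if $\alpha^{-1}\gamma\in G(\Q)\mathcal K$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If (2) fails, then $\sigma$ sends some root of unity $\zeta$ to neither $\zeta$ nor $\zeta^{-1}$, and Proposition \ref{prop:negative} applies.

Assume (2). For each $N$, the automorphism $\sigma$ either fixes or inverts the $N$-th roots of unity. Letting $N$ run over the factorials, we see that the same alternative holds for all $N$. Complex conjugation induces a homeomorphism of complements, so we may assume that $\sigma$ fixes all roots of unity.

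Let $\A$ consist of subspaces of codimension at least $2$. Then $Y=M_\A$ and $Y'=M_{\A^\sigma}$ have the homotopy types of simply connected finite complexes. The two arrangements have the same combinatorics, so by \cite{DCP95} there is an equivalence $\alpha\colon Y_\Q\to Y'_\Q$. By Lemma \ref{lem:rational}, the element $h=\alpha^{-1}\gamma\in G(\Ad)$ acts on cohomology by a matrix with rational entries.

Let $G_0$ be the kernel of the action of $G$ on cohomology. The quotient $G/G_0$ is a closed subgroup of $\mathrm{GL}(H^*(Y;\Q))$, so the image of $h$ lies in $(G/G_0)(\Q)$. Since $G_0$ is unipotent, the map $G(\Q)\to(G/G_0)(\Q)$ is surjective. Hence $h\in G(\Q)\,G_0(\Ad)$. Again by unipotence, $G_0(\Q)$ is dense in $G_0(\Ad)$, and so
\[ G_0(\Ad)=G_0(\Q)\,\big(\mathcal K\cap G_0(\Ad)\big). \]
Therefore $h\in G(\Q)\mathcal K$, and $M_{\A^\sigma}\simeq M_\A$ by Theorem \ref{thm:genus}.
\end{proof}

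\end{document}
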